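# Gaussian divisors and the half-dimensional sieve: Why shortest isogeny paths are hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Supersingular isogeny graphs are optimal expanders and the basis of isogeny-based cryptography. Once the endomorphism rings of two vertices are known, some path between them can be found efficiently, under the generalized Riemann hypothesis. Whether the same holds for a shortest path, or for an isogeny of prescribed degree, has remained open. We show that both problems are NP-hard under randomized reductions, for every fixed prime $\ell$ and with the endomorphism rings given. In characteristic $p$, it is even NP-hard to approximate the distance within an additive error of $(\log p)^{1-\varepsilon}$. No unproved hypothesis is used. The proof adapts an idea of Schulz and Telha from inventory theory: a heavy weight pins one of two variables, and the other is left to search among the divisors of a number chosen by the reduction.

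## 1. Introduction

Some graphs are far too large to write down, although the neighbors of any vertex are easy to list. Number theory supplies examples with optimal expansion, in which any two vertices are joined by a short path. Their algebraic structure can often be used to find such a path. How difficult is it to find a *shortest* one? In this paper, we answer this question for supersingular isogeny graphs. We first recall these graphs and the problems studied on them.

### 1.1. Supersingular Isogeny Graphs

Fix a prime $\ell$, and let $p\ne\ell$ be a prime given in binary. The graph $G_\ell(p)$ has about $p/12$ vertices, the supersingular elliptic curves over $\overline{\mathbb F}_p$ up to isomorphism. Each is named by its $j$-invariant in $\mathbb F_{p^2}$. The edges are the isogenies of degree $\ell$, so $\operatorname{dist}(E,E')$ is the least $k$ for which an isogeny $E\to E'$ of degree $\ell^k$ exists. The graph is Ramanujan and has diameter $O(\log p)$ (Pizer 1990).

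Cryptographic schemes, beginning with Charles et al. (2009), rely on the difficulty of finding any path at all. The known algorithms for connecting two curves take exponential time; see Delgado (2026) for the bound $p^{1/3+o(1)}$.

### 1.2. Path Problems

The situation changes when the endomorphism rings of the two curves are known. Kohel et al. (2014) gave a heuristic polynomial-time algorithm that then finds a path, and Wesolowski (2021) gave a rigorous one under the generalized Riemann hypothesis (GRH). Their paths are in general not shortest. This leaves two problems:

> **Distance:** Given $p$, two vertices $E,E'$ of $G_\ell(p)$, and $k$, is $\operatorname{dist}(E,E')\le k$?
>
> **FixedDegree:** Given $p$, supersingular curves $E,E'$, and $d$, is there an isogeny $E\to E'$ of degree $d$?

With known endomorphism rings, lattice reduction finds isogenies of degree up to about $p^{1/2}$ (Galbraith et al. 2016). For larger degrees, Benčina et al. (2024) give improved algorithms, which are in general still exponential. To our knowledge, no NP-hardness result was known for either problem.

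### 1.3. Main Results

A *randomized reduction* is a probabilistic polynomial-time map that preserves the answer with probability at least $2/3$.

**Theorem 1.** *Fix a prime $\ell$.*

*(a) Distance is NP-complete under randomized reductions.*

*(b) FixedDegree is NP-hard under randomized reductions, even if $d$ is a power of $\ell$.*

*Both statements hold even if the input includes the two endomorphism rings and some isogeny between the curves.*

Our starting point is the work of Schulz and Telha (2020) on joint replenishment with two items. They give one item so much weight that its period is pinned to a number $M$. The best period of the other item is then a divisor of $M$. Following Shor (2011), they encode an NP-complete problem in the choice of this divisor, using primes whose existence they derive from the Riemann hypothesis. In our setting, the degree of an isogeny is a sum of two terms, and $p$ is the heavy weight.

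The closest earlier hardness results concern related arithmetic structures. Parzanchevski and Sarnak (2018) and Sardari (2017) proved that representing $N$ as a sum of squares is NP-complete under randomized reductions when angular or congruence conditions are imposed. They encode a subset by conjugating Gaussian primes, and they too pin the remaining coordinates. We borrow Sardari's congruence version of this encoding. These results are offered as evidence that optimal navigation is hard for golden gates and for Lubotzky–Phillips–Sarnak graphs. They do not prove it, because a path requires $N$ to be a power of a fixed prime, whereas their $N$ is produced by the reduction.

We overcome this obstacle in isogeny graphs by choosing $p$ last, so that the degree comes out as a power of $\ell$. (Tailoring $p$ to a norm equation also occurs in the cryptanalysis of de Quehen et al. (2021).) We further replace Gaussian primes by random Gaussian integers, and we add a randomization that yields a large gap.

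**Theorem 2.** *Fix a prime $\ell$ and $0<\varepsilon<1$. It is NP-hard under randomized reductions to distinguish $\operatorname{dist}(E,E')=k$ from $\operatorname{dist}(E,E')>k+(\log p)^{1-\varepsilon}$, even with the additional input of Theorem 1.*

Since all distances are $O(\log p)$, no exponent above $1$ is possible here.

Sections 2 and 3 prove Theorems 1 and 2, and Section 4 discusses their scope. The appendix shows that a suitable prime $p$ can be found.

## 2. Shortest Isogeny Paths Are At Least As Hard As Exact Cover

An instance of Exact Cover consists of sets $S_1,\dots,S_n\subseteq\{1,\dots,m\}$. The question is whether there is an index set $J$ such that every element lies in exactly one $S_j$ with $j\in J$. This problem is NP-complete (Karp 1972). By repeating a set, we may assume that $n\ge m$ and that $n$ exceeds any given constant. Implied constants may depend on $\ell$ and $\varepsilon$.

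### 2.1. From Paths to Divisors

Let $p\equiv3\pmod 4$, and let $E_0$ be the supersingular curve $y^2=x^3+x$. It has an automorphism $i$ of order four and the Frobenius endomorphism $\phi$, with $\phi^2=-p$ and $\phi i=-i\phi$. The following description is standard (Kohel et al. 2014, Galbraith et al. 2020):
$$
\operatorname{End}(E_0)=\Big\{\tfrac{s+t\phi}{2}: s,t\in\mathbb Z[i],\ s\equiv it \!\!\pmod 2\Big\},\qquad \deg\tfrac{s+t\phi}{2}=\tfrac{|s|^2+p|t|^2}{4}.
$$
The next lemma is an explicit case of Deuring's correspondence.

**Lemma 1.** *Let $f<p$ be a product of distinct primes congruent to $3$ modulo $4$, and let $\sigma\in\mathbb Z[i]$ satisfy $|\sigma|^2\equiv-p\pmod f$. There is a supersingular curve $E_1$ that is joined to $E_0$ by an isogeny of degree $d$ if and only if*
$$
|s|^2+p|t|^2=4fd,\qquad s\equiv it\pmod 2,\qquad s\equiv\sigma t\pmod f
$$
*has a solution $s,t\in\mathbb Z[i]$. The curve $E_1$, its endomorphism ring, and an isogeny $E_0\to E_1$ can be computed in expected time polynomial in $\log p$ and the largest prime factor of $f$.*

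*Proof.* Put $\theta=\sigma+\phi$, and let $r$ be a prime factor of $f$. Then $r$ divides $\deg\theta=|\sigma|^2+p$, but $\theta/r\notin\operatorname{End}(E_0)$. Hence $C_r=E_0[r]\cap\ker\theta$ has order $r$. Let $C=\sum_{r\mid f}C_r$, and let $\psi:E_0\to E_1=E_0/C$ be the quotient map, of degree $f$.

For an endomorphism $\alpha=(s+t\phi)/2$, we have $2\alpha=t\theta+(s-\sigma t)$. Thus $2\alpha$ acts on $C_r$ as $s-\sigma t$ does. Since $\mathbb Z[i]/r$ is a field, $s-\sigma t$ is either divisible by $r$ or invertible on $E_0[r]$. So $\alpha$ kills $C$ if and only if $s\equiv\sigma t\pmod f$.

The endomorphisms that kill $C$ are exactly the maps $\chi\psi$ with $\chi:E_1\to E_0$, and $\deg\chi\psi=f\deg\chi$. This proves the equivalence; dual isogenies give the other direction of travel.

These endomorphisms form an explicit left ideal of norm $f$. Its right order is isomorphic to $\operatorname{End}(E_1)$ and is found by linear algebra. Each $C_r$ is stable under $\phi^2=-p$, so its points lie in an extension of $\mathbb F_{p^2}$ of degree less than $r$. Vélu's formulas, applied one prime at a time, therefore compute $\psi$ within the stated time (Galbraith et al. 2020, Lemma 5). ∎

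Now take $d=\ell^k$, and suppose that $p$ lies between $N/2$ and $N$, where $N=4f\ell^k$. The weight $p$ then pins $t$ to a unit, so $|s|^2=N-p$. If $N-p=|P|^2$ for a Gaussian integer $P$, then $s$ arises from $P$ by conjugating one of its divisors. We give $P$ one factor for each set $S_j$, and we use the congruence modulo $f$ to test whether the conjugated factors form an exact cover.

### 2.2. Detailed Reduction

One construction serves both theorems. For Theorem 1, take $\varepsilon=1/2$.

**Parameters.** Put
$$
\kappa=\lceil4/\varepsilon\rceil,\qquad g=n^\kappa,\qquad k=n^{\kappa+4},\qquad L=\ell^g,\qquad h=\lceil5\log_2L\rceil .
$$
Among the primes congruent to $1$ modulo $4$ other than $\ell$, let $K_1$ be the product of the first $h$ and $K_2$ the product of the next $h$. For each of these primes, fix a Gaussian prime $\rho\equiv1\pmod2$ of that norm.

Let $r_1<r_2<\cdots$ be the primes congruent to $3$ modulo $4$ that exceed $n$ and $\ell$. Put $F=r_{m+1}\cdots r_{m'}$, where $m'$ is the least index for which
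$$
F\ge L^6K_2^2. \tag{1}
$$
Set $f=r_1\cdots r_mF$ and $N=4f\ell^k$. By the prime number theorem modulo $4$, all primes used are $O(g\log g)$, and so are $\log K_2$ and $\log f$. Hence $\log N$ has order $n^{\kappa+4}$.

For $a\le m$, the elements of norm one in the field $\mathbb Z[i]/r_a$ form a cyclic group of order $r_a+1$. Choose a generator $u_a$. By Hilbert's Theorem 90, there is a $z_a$ with $\bar z_a/z_a=u_a$. Both are found by exhaustive search. Define the target $\xi$ by
$$
\xi\equiv u_a\pmod{r_a}\quad(a\le m),\qquad \xi\equiv1\pmod F .
$$
Note that $|\xi|^2\equiv1\pmod f$.

**Trials.** A *trial* takes $K\in\{K_1,K_2\}$ and a positive integer $D$ coprime to $f$. It sets $q=2\ell Df$ and makes three random choices.

1. For $j=1,\dots,n$, independently choose $\pi_j$ uniformly among the Gaussian integers with both coordinates in $[0,2q^2)$ that satisfy
$$
\pi_j\equiv1\pmod{2\ell DF},\qquad \pi_j\equiv\begin{cases}z_a&\text{if }a\in S_j\\ 1&\text{if }a\notin S_j\end{cases}\pmod{r_a}\quad(a\le m).
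$$
These conditions fix one invertible class modulo $q$. Put $Q=K\prod_j|\pi_j|^2$.
2. For each prime factor of $K$, choose $\rho$ or $\bar\rho$ by a fair coin. Let $R$ be the product of the choices, so that $|R|^2=K$.
3. Choose $w\in\mathbb Z[i]$ uniformly with $|\operatorname{Re}w|,|\operatorname{Im}w|\le\sqrt{N/Q}$.

Put
$$
P=R\,\pi_1\cdots\pi_n\,w,\qquad p=N-|P|^2=N-Q|w|^2 .
$$
The trial *succeeds* if $w\equiv i\pmod2$ and $p$ is a prime larger than $N/2$. This can be tested in polynomial time (Agrawal et al. 2004). The factor $R$ is needed only in Section 3.

A *round* consists of a trial with $(K,D)=(K_1,K_2)$, which produces a value $Q=Q_1$, followed by a trial with $(K,D)=(K_2,Q_1)$, which produces $Q=Q_2$. Two trials are used to avoid a possible Siegel zero.

**Lemma 2.** *A round takes polynomial time and contains a successful trial with probability $\Omega((\log N)^{-2})$.*

*Proof.* The congruences on the $\pi_j$ make $Q_1$ and $Q_2$ coprime to each other and to $N$. Both are odd norms, and hence congruent to $1$ modulo $4$. We have $\log Q_1=O(ng\log g)$ and $\log Q_2=O(n^2g\log g)$, which gives the running time. It also gives
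$$
\log Q_1,\ \log Q_2\le n^{\kappa+3}\le(\log N)^{1-\eta},\qquad \eta=1/(2\kappa+8).
$$

By Proposition 1 in the appendix, for some $Q\in\{Q_1,Q_2\}$ there are at least $N/(Q\log^2N)$ odd sums of two squares $v<N/(2Q)$ for which $N-Qv$ is prime. Each such $v$ equals $|w|^2$ for some $w\equiv i\pmod 2$. Step 3 chooses among $O(N/Q)$ values of $w$, and the claim follows. ∎

The reduction runs $n\lceil\log^2N\rceil$ rounds and takes the first successful trial. By Lemma 2, there is one with probability $1-o(1)$.

In a successful trial, $P\equiv i\pmod2$, so $p\equiv3\pmod4$. Moreover, $P$ is invertible modulo $f$, since a common prime factor of $|P|^2$ and $f$ would divide the prime $p>f$. The element $\sigma=\xi P$ satisfies $|\sigma|^2\equiv-p\pmod f$, so Lemma 1 applies.

The reduction outputs $p$, $E_0$, $E_1$ and $k$, together with the endomorphism rings and $\psi$. We cut off its randomized subroutines after polynomial time, at the cost of an error probability $o(1)$. If a subroutine or every trial fails, it outputs a fixed instance.

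By Lemma 1, the two curves are joined by an isogeny of degree $\ell^{k+e}$ if and only if the system
$$
|s|^2+p|t|^2=\ell^eN,\qquad s\equiv it\pmod2,\qquad s\equiv\xi Pt\pmod f \tag{2}
$$
has a solution. Here $e\ge-k$ is an integer.

**Lemma 3.** *In a successful trial, every solution of (2) has $e\ge0$ and $0<|t|^2<2\ell^e$.*

*Proof.* If $t=0$, then $f\mid s$, so $f^2$ divides $4f\ell^{k+e}$. This is impossible. Hence $N/2<p\le p|t|^2\le\ell^eN$, which gives both claims. ∎

Call a solution *pinned* if $|t|^2=\ell^e$, and *stray* otherwise. By Lemma 3, every solution with $e=0$ is pinned. A pinned solution satisfies $|s|^2=\ell^e(N-p)=|tP|^2$.

**Lemma 4.** *If an exact cover exists, then (2) has a solution with $e=0$ in every successful trial. If none exists, the probability that a given trial succeeds and (2) has a pinned solution with $e\le g$ is $O(1/L)$.*

*Proof.* The proof has four parts.

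*Conjugating whole factors.* Consider a successful trial. For $J\subseteq\{1,\dots,n\}$, let $P_J$ be obtained from $P$ by replacing $\pi_j$ with $\bar\pi_j$ for all $j\in J$. Let $c_a$ be the number of $j\in J$ with $a\in S_j$. Then
$$
P_J\equiv P\pmod{2F},\qquad P_J\equiv u_a^{c_a}P\pmod{r_a}.
$$
The order of $u_a$ exceeds $n$, and $0\le c_a\le n$. Therefore
$$
P_J\equiv\xi P\pmod f\quad\Longleftrightarrow\quad J\text{ is an exact cover}. \tag{3}
$$
If $J$ is an exact cover, then $(s,t)=(P_J,1)$ solves (2) with $e=0$. From now on, assume that there is no exact cover.

*Conjugating other divisors.* Let $(s,t)$ be a pinned solution with $e\le g$. Since $|s|=|tP|$, unique factorization gives $s=\zeta\,tP\,\bar\delta/\delta$ for a unit $\zeta$ and a divisor $\delta$ of $tP$. Write $\delta=\delta_0\delta_1\cdots\delta_{n+1}$, where $\delta_0\mid tR$, $\delta_j\mid\pi_j$ for $1\le j\le n$, and $\delta_{n+1}\mid w$.

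Let $J$ be the set of $j\in\{1,\dots,n\}$ with $|\delta_j|^2>|\pi_j|$. Put $\mu_j=\bar\pi_j/\bar\delta_j$ for $j\in J$, and $\mu_j=\delta_j$ for all other $j\in\{0,\dots,n+1\}$. For $j\in J$, we have $\bar\delta_j/\delta_j=(\bar\pi_j/\pi_j)(\bar\mu_j/\mu_j)$. With $\mu=\prod_j\mu_j$, it follows that
$$
s\mu=\zeta\,tP_J\,\bar\mu .
$$
Modulo $F$, we have $s\equiv tP\equiv tP_J$, and this class is invertible. Hence $F$ divides $\mu-\zeta\bar\mu$. If $\mu=\zeta\bar\mu$, then $s=tP_J$. Since $t$ is invertible modulo $f$, (2) and (3) would then make $J$ an exact cover.

So $\mu$ is *bad*, by which we mean that $\mu-\zeta\bar\mu$ is a nonzero multiple of $F$ for some unit $\zeta$. In addition, $0<|\mu|\le|tP|\le N$, and:

- (i) $|\mu_0|^2\le LK_2$;
- (ii) for $1\le j\le n$, $\mu_j$ divides $\pi_j$ or $\bar\pi_j$, and $|\mu_j|\le|\pi_j|^{1/2}\le2q$;
- (iii) $\mu_{n+1}$ divides $w$, and $w\ne0$.

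*The probability of a fixed tuple.* Fix nonzero $\mu_0,\dots,\mu_{n+1}$. The indicator of (i) is at most $LK_2/|\mu_0|^2$.

For (ii), write $\pi_j=b_j+qx_j$, where $b_j$ is fixed and coprime to $q$, and $x_j$ is uniform on a $2q\times2q$ grid. Divisibility by $\mu_j$ confines $x_j$ to at most one class modulo $\mu_j$. For $|\mu_j|\le2q$, such a class contains at most $(2\sqrt2\,q/|\mu_j|+1)^2\le6(2q)^2/|\mu_j|^2$ grid points. So (ii) has probability at most $12/|\mu_j|^2$, independently for each $j$.

Given the $\pi_j$, condition (iii) has probability $O(1/|\mu_{n+1}|^2)$. Altogether, the tuple satisfies (i)–(iii) with probability $O(12^nLK_2/|\mu|^2)$.

*Summing over tuples.* Let $\nu(\mu)$ be the number of ordered factorizations of $\mu$ into $n+2$ Gaussian integers. All sums below range over $0<|\mu|\le N$.

If $\mu=x+iy$ is bad, then one of $x$, $y$, $x+y$, $x-y$ equals $bF$ for an integer $b$ with $1\le|b|\le2N$. Along each such line, the sum of $|\mu|^{-2}$ is $O(1/(|b|F))$. Hence
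$$
\sum_{\mu\text{ bad}}|\mu|^{-2}=O\big((\log N)/F\big).
$$
By unique factorization, any two factorizations of $\mu$ are the row products and the column products of some $(n+2)\times(n+2)$ matrix over $\mathbb Z[i]$. Hence
$$
\sum_\mu\frac{\nu(\mu)^2}{|\mu|^2}\le\Big(\sum_\mu|\mu|^{-2}\Big)^{(n+2)^2}=\exp\big(O(n^2\log n)\big).
$$
By the Cauchy–Schwarz inequality and (1), the probability in question is at most
$$
O(12^nLK_2)\sum_{\mu\text{ bad}}\frac{\nu(\mu)}{|\mu|^2}\le\frac{LK_2}{\sqrt F}\exp\big(O(n^2\log n)\big)\le\frac{\exp(O(n^2\log n))}{L^2}.
$$
This is $O(1/L)$, because $L\ge2^{n^3}$. ∎

In summary, suppose that some trial succeeds. If an exact cover exists, then $\operatorname{dist}(E_0,E_1)=k$ by Lemmas 3 and 4. If none exists, a union bound over the polynomially many trials shows that, except with probability $o(1)$, there is no isogeny of degree $\ell^{k'}$ with $k'\le k$.

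Finally, Distance belongs to NP. A shortest path has $O(\log p)$ edges, and each edge is checked with the modular polynomial of level $\ell$. We have proved the first theorem.

**Theorem 1 (restated).** *Under randomized reductions, Distance is NP-complete and FixedDegree is NP-hard, even for $d$ a power of $\ell$ and with the endomorphism rings and a connecting isogeny given.*

## 3. Going Beyond Exact Distances

For paths longer than $k$, the weight $p$ no longer pins $t$. Lemma 4 already covers pinned solutions up to length $k+g$, so it remains to exclude stray ones.

This is the purpose of $R$. Its $2^h$ possible values all have the same norm, so they lead to the same prime $p$. However, they lead to different congruences in (2). We show that the stray solutions of the norm equation are too few to satisfy more than a small fraction of these congruences.

**Lemma 5.** *The probability that a given trial succeeds and (2) has a stray solution with $e\le g$ is $O((\log N)/L)$.*

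*Proof.* Fix the $\pi_j$, and hence $Q$. Put $V=N/(2Q)$ and $v=|w|^2$. Success requires $1\le v\le V$ and does not depend on $R$. Since $L$ and $Q$ are $N^{o(1)}$, we have $\sqrt{LN}\le V$.

*The distribution of $v$.* Let $r_2(v)$ be the number of Gaussian integers of norm $v$. Step 3 chooses among at least $V$ values of $w$. By the classical bound $\sum_{v\le V}r_2(v)^2=O(V\log V)$, the event that $v\le V$ and $r_2(v)>L$ has probability $O((\log N)/L)$. We discard this event. Every remaining value $v\le V$ occurs with probability at most $L/V$.

*Solutions of the norm equation.* By Lemma 3, there are $O(L)$ possible pairs $(e,t)$, and each has $0<|t|^2<2\ell^e\le2L$. Fix a pair with $|t|^2\ne\ell^e$. The norm equation in (2) reads
$$
|s|^2=A+Bv,\qquad A=N(\ell^e-|t|^2)\ne0,\qquad B=Q|t|^2 .
$$
Since $Q$ is coprime to $N$,
$$
\gcd(A,B)\le|t|^2\,\big|\ell^e-|t|^2\big|\le2L^2 .
$$
We may assume that $0<A+Bv\le LN$. Indeed, $s=0$ would force $F\mid t$, whereas $0<|t|<F$.

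The number of possible $s$ is at most four times the number of divisors of $A+Bv$. It is therefore at most eight times the number of divisors $d\le V$. For a given $d$, the congruence $Bv\equiv-A\pmod d$ is solvable only if $\gcd(B,d)$ divides $A$. In that case $\gcd(B,d)\le2L^2$, and the congruence has $O(L^2V/d)$ solutions $v\le V$.

Summing over $d$ gives $O(L^2V\log N)$ pairs $(v,s)$. The expected number of stray triples $(e,t,s)$ that satisfy the norm equation is therefore at most
$$
O(L)\cdot\frac LV\cdot O(L^2V\log N)=O(L^4\log N).
$$

*The congruence.* Fix a $w$ for which the trial succeeds. The set of these triples does not depend on $R$. Suppose that one triple satisfied $s\equiv\xi Pt\pmod F$ for two values $R\ne R'$. Since $\xi\pi_1\cdots\pi_nw$ is invertible modulo $F$, this would give $F\mid t(R-R')$. But (1) implies
$$
0<|t(R-R')|\le2\sqrt{2LK_2}<F.
$$
So each triple satisfies the congruence with probability at most $2^{-h}\le L^{-5}$, and the lemma follows. ∎

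If an exact cover exists, the output has distance $k$ with probability $1-o(1)$. Otherwise, Lemmas 3–5 and a union bound over the trials show that the distance exceeds $k+g$ with probability $1-o(1)$. Since $\log p=O(n^{\kappa+4})$ and $(\kappa+4)(1-\varepsilon)<\kappa$, we have $g\ge(\log p)^{1-\varepsilon}$ for large $n$. This completes the proof.

**Theorem 2 (restated).** *It is NP-hard under randomized reductions to distinguish $\operatorname{dist}(E,E')=k$ from $\operatorname{dist}(E,E')>k+(\log p)^{1-\varepsilon}$, even with the endomorphism rings and a connecting isogeny given.*

## 4. Concluding Remarks

Endomorphism rings make it easy to find a path, at least under GRH. Our results show that they do not make it easy to find a shortest or nearly shortest one, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. A polynomial-time quantum algorithm would likewise imply $\mathrm{NP}\subseteq\mathrm{BQP}$. Since the reduction knows the kernel ideal of $\psi$, the same conclusions apply to the quaternion problem of finding an equivalent ideal of least $\ell$-power norm.

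These are worst-case statements. The prime $p$ and the curves are specially constructed, and $k$ lies slightly below the typical distance $\log_\ell p$. The theorems do not base any cryptosystem on NP-hardness. Nor do they exclude an algorithm that always finds a path of length $(1+o(1))\log_\ell p$.

We have not settled the corresponding questions for golden gates or Lubotzky–Phillips–Sarnak graphs. Our argument uses the freedom to choose a prime that enters the norm equation linearly, and those settings offer no such prime. It also remains open whether the reduction can be made deterministic.

## Appendix. There Are Enough Suitable Primes

Hooley (1957), under GRH, and Linnik (1963), unconditionally, showed that every large integer is a prime plus a sum of two squares. Wesolowski (2021) proved a version with large coefficients under GRH. We need only a weak lower bound, but we need it unconditionally and with a large coefficient $Q$. The proof follows the sieve argument of Iwaniec (1972).

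**Proposition 1.** *Fix $0<\eta\le1/2$, and let $N$ be a sufficiently large multiple of $4$. Let $Q_1,Q_2\le\exp((\log N)^{1-\eta})$ be positive integers that are congruent to $1$ modulo $4$, coprime to $N$, and coprime to each other. For at least one $Q\in\{Q_1,Q_2\}$, there are at least $N/(Q\log^2N)$ odd sums of two squares $v<N/(2Q)$ for which $N-Qv$ is prime.*

The notation below is local to this appendix. Write $\lambda=\log N$, let $p,r,r'$ denote primes, and let $\varphi$ be Euler's function. A starred sum ranges over primitive characters. Put
$$
\Theta(\chi)=\sum_{N/2<p\le N}\chi(p)\log p,
$$
with $N/2$ subtracted when $\chi$ is the character of conductor $1$. We use four published results.

**(A) The half-dimensional sieve** (Friedlander and Iwaniec 2010, Theorem 11.13 and Chapter 14). Consider a finite sequence of integers with nonnegative weights, and a set $\mathcal P$ of primes. For squarefree $d$ composed of primes in $\mathcal P$, let the multiples of $d$ have total weight $\omega(d)X+E_d$. Assume that $\omega$ is multiplicative, that $0\le\omega(r)<1$, and that
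$$
\prod_{r\in\mathcal P,\ y\le r<y'}(1-\omega(r))^{-1}\le\Big(\frac{\log y'}{\log y}\Big)^{1/2}\Big(1+\frac{c_0}{\log y}\Big)\qquad(2\le y<y').
$$
If $D=z^s$ with $1\le s\le2$, then the members with no prime factor in $\mathcal P$ below $z$ have total weight at least
$$
X\prod_{r\in\mathcal P,\ r<z}(1-\omega(r))\,\Big(c\sqrt{s-1}-O_{c_0}\big((\log D)^{-1/6}\big)\Big)-\sum_{d\le D}|E_d|,
$$
where $c>0$ is absolute.

**(B) Gallagher's prime number theorem** (Gallagher 1970; Montgomery and Vaughan 1975, Lemmas 4.1 and 4.3). There are absolute constants $c_1,c_2>0$ such that, for $\exp(\sqrt\lambda)\le T\le N^{c_1}$,
$$
\sum_{q\le T}\ \sideset{}{^*}\sum_{\chi\bmod q,\ \chi\ne\chi_1}|\Theta(\chi)|\ll N\exp(-c_2\lambda/\log T).
$$
Here $\chi_1$ is at most one exceptional real character, whose $L$-function has a real zero within $O(1/\log T)$ of $1$. By Siegel's theorem, its conductor satisfies $q_1\gg_A(\log T)^A$ for every $A$.

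**(C) Vaughan's mean value theorem** (Davenport 2000, Chapter 28). After partial summation and removal of prime powers, it states that for $1\le T\le U\le N$,
$$
\sum_{T<q\le U}\frac1{\varphi(q)}\sideset{}{^*}\sum_{\chi\bmod q}|\Theta(\chi)|\ll\big(N/T+N^{5/6}+N^{1/2}U\big)\lambda^5 .
$$

**(D) The upper-bound sieve** (Halberstam and Richert 1974, Theorem 3.12). Let $b\ge1$ be coprime to the even number $N$, and let $y\ge2$. The number of primes $r'\le y$ for which $N-br'$ is prime is $\ll\frac{bN}{\varphi(bN)}\frac{y}{\log^2y}$, uniformly in $b$ and $N$.

*Proof of Proposition 1.* Put
$$
T=\exp(2\lambda^{1-\eta}),\qquad\delta=\lambda^{-\eta/2},\qquad D=N^{1/2-\delta},\qquad z=N^{1/2-2\delta}.
$$

*The choice of $Q$.* If $\chi_1$ exists, then $q_1\ge\lambda^{12}$ for large $N$. Since $Q_1$ and $Q_2$ are coprime, one of them satisfies $\gcd(Q,q_1)\le\sqrt{q_1}$, and we choose it. If $\chi_1$ does not exist, we choose either one.

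*The sequence.* Consider the primes $p\in(N/2,N)$ with $p\equiv N\pmod Q$ and $p\equiv3\pmod4$. Give $v=(N-p)/Q$ the weight $\log p$. Every such $v$ is less than $N/(2Q)$, congruent to $1$ modulo $4$, and coprime to $N$.

Let $\mathcal P$ consist of the primes $r\equiv3\pmod4$ that do not divide $N$. For $d$ as in (A), the condition $d\mid v$ places $p$ in one reduced class modulo $4Qd$. Accordingly, set
$$
X=\frac{N}{2\varphi(4Q)},\qquad\omega(d)=\frac{\varphi(Q)}{\varphi(Qd)}.
$$
Then $\omega(r)$ is $1/r$ or $1/(r-1)$. By Mertens' theorem modulo $4$, the hypothesis of (A) holds with an absolute $c_0$, and $\prod_{r\in\mathcal P,\,r<z}(1-\omega(r))\gg\lambda^{-1/2}$.

*The remainder terms.* We claim that $\sum_{d\le D}|E_d|\ll N/(Q\lambda^2)$.

First suppose that $q_1\mid4Qd$. Then $d$ is a multiple of $q_1/\gcd(q_1,4Q)\ge\lambda^6/4$. By the trivial bound $|E_d|\ll\lambda N/(Qd)$, these $d$ contribute $O(N/(Q\lambda^4))$.

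For all other $d$, orthogonality of characters gives
$$
|E_d|\le\frac1{\varphi(4Qd)}\sum_{q\mid4Qd}\ \sideset{}{^*}\sum_{\chi\bmod q}|\Theta(\chi)|,
$$
and $\chi_1$ does not occur in this sum. Since $\sum_{d\le D}1/\varphi(4Qd)\ll\lambda^2/Q$, (B) shows that the conductors $q\le T$ contribute
$$
\ll(N/Q)\,\lambda^2\exp(-c_2\lambda^\eta/2).
$$

For the conductors $q>T$, put $U=4QD$. The sum of $1/\varphi(q')$ over the multiples $q'\le U$ of $q$ is $O(\lambda/\varphi(q))$. For large $N$, we have $N^\delta\ge T^2\ge QT$, so $N^{1/2}U\le4N/T$. Also, $N^{5/6}\le N/T$. By (C), these conductors contribute $O(\lambda^6N/T)$. As $T\ge Q\exp(\lambda^{1-\eta})$, the claim follows.

*The lower bound.* In (A), we have $2\delta\le s-1\le1$. Moreover, $\sqrt\delta\ge\lambda^{-1/8}$, which dominates $(\log D)^{-1/6}$. Hence the $v$ that survive the sieve have total weight
$$
\gg(N/Q)\,\lambda^{-1/2}\delta^{1/2}. \tag{4}
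$$

*Survivors that are not sums of two squares.* A survivor is congruent to $1$ modulo $4$. It therefore has an even number of prime factors congruent to $3$ modulo $4$, counted with multiplicity. All of them are at least $z$, and $z^3>N$.

So a survivor that is not a sum of two squares has the form $v=arr'$, where $z\le r\le r'$ and all prime factors of $a$ are congruent to $1$ modulo $4$. Here $r\le\sqrt N$ and $a\le N/z^2=N^{4\delta}$.

For fixed $a$ and $r$, apply (D) with $b=Qar$, which is coprime to $N$, and $y=N/b\ge N^{1/3}$. Since $bN/\varphi(bN)\ll\log\lambda$, these survivors have total weight
$$
\ll\lambda\cdot\frac{N\log\lambda}{Q\lambda^2}\sum_a\frac1a\sum_{z\le r\le\sqrt N}\frac1r .
$$
By Mertens' theorem, the sum over $r$ is $O(\delta)$, and
$$
\sum_a\frac1a\le\prod_{r\equiv1\ (4),\ r\le N^{4\delta}}\Big(1-\frac1r\Big)^{-1}\ll(\delta\lambda)^{1/2}.
$$
Their total weight is thus $O\big((N/Q)\lambda^{-1/2}\delta^{3/2}\log\lambda\big)$. This is negligible compared with (4), because $\delta\log\lambda\to0$.

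The sums of two squares therefore carry the weight (4). Each has weight at most $\lambda$, so their number is $\gg(N/Q)\lambda^{-13/8}$. This exceeds $N/(Q\lambda^2)$ for large $N$. ∎

Siegel's theorem makes the threshold for $N$ ineffective. This affects only the constant size to which instances are padded, and not the existence of the reduction.
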